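\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{algorithm}
\usepackage{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\setlist[enumerate]{label=(\arabic*),noitemsep}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{openquestion}[theorem]{Open Question}

\def\dd{\mathinner{.\,.}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\defproblem}[3]{\par\medskip\noindent\fbox{\begin{minipage}{0.96\columnwidth}
\textsc{#1}\\ \textbf{Input:} #2\\ \textbf{Output:} #3\end{minipage}}\par\medskip}

\title{String Matching in a Stream:\\ Sublogarithmically Many Words Suffice, Constantly Many Do Not}
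\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In streaming string matching, a pattern of length $m$ and then a text of length $n$ pass by once, and every occurrence must be announced as soon as it ends. Porat and Porat [FOCS 2009] showed that a randomized algorithm can do this with $\cO(\log m)$ words of $\cO(\log n)$ bits. Their algorithm was later simplified and made real-time. To our knowledge, its space bound has never been improved, and for $n$ polynomial in $m$ even $\cO(1)$ words had not been ruled out. We show that the truth lies strictly between the two:
\begin{enumerate}
\item $\cO(\log m/\log\log m)$ words suffice. The algorithm reads the pattern once, spends $\polylog n$ time per character, and is correct with high probability.
\item $\Omega(\sqrt{\log m})$ words are necessary whenever $\log^2 n\le m\le n/2$. This holds unconditionally and for binary strings. If $m\le\sqrt n$, it holds even for constant error probability.
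\end{enumerate}
The upper bound shares an idea with the three-block algorithm of Angrick et al.\ [arXiv 2026] for string matching in graphs: the partial matches of one length scale form an arithmetic progression, and only the end of its periodic region can tell them apart.
\end{abstract}

\section{Introduction}

The occurrences of a pattern $P=P[1\dd m]$ in a text $T=T[1\dd n]$ can be listed in linear time~\cite{KMP77}. If both strings stay readable, a constant number of additional words is enough~\cite{CP91}. A device that monitors a data stream is in a different position: it sees each character once, and it may be unable to store even the pattern. The resource that matters then is its total memory.

\subsection{String Matching in a Stream and the State of the Art}

We study the following problem.

\defproblem{Streaming String Matching (SSM)}
{Integers $m\le n$, then one pass over $P[1\dd m]$, then one pass over $T[1\dd n]$. The characters are integers bounded by $n^{\cO(1)}$.}
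{After each character $T[e]$, whether $P$ is a suffix of $T[1\dd e]$.}

The \emph{error} of an algorithm is the probability, on the worst fixed input, that at least one of its $n$ answers is wrong. A \emph{word} has $\Theta(\log n)$ bits. A deterministic algorithm has to remember the whole pattern. Porat and Porat~\cite{PP09} discovered that randomization saves an exponential factor.

\begin{theorem}[\cite{PP09,EJS10,BG14}]\label{thm:old}
For every constant $c$, SSM can be solved with error $n^{-c}$ in $\cO(\log m)$ words.
\end{theorem}

Erg\"un, Jowhari, and Sa\u{g}lam~\cite{EJS10} gave a simpler algorithm that needs no offline preprocessing of the pattern. Breslauer and Galil~\cite{BG14} achieved constant time per character. All three algorithms use $\cO(\log n\log m)$ bits. For $n$ polynomial in $m$, the best lower bound we know of is the $\Omega(\log n)$ bits needed to test two strings for equality.

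\subsection{Our Motivation}

The algorithms behind Theorem~\ref{thm:old} group the partial matches by length into the \emph{scales} $[2^j,2^{j+1})$, and they keep a few fingerprints for each scale. The resulting logarithmic factor is inherited by streaming algorithms for dictionary matching~\cite{CFPSS15} and for matching with mismatches~\cite{CKP19}. It is thus natural to ask whether the factor belongs to the problem or to the method.

\begin{center}
\emph{Does SSM need a word of memory for each of the $\log m$ scales?\\ If not, do $\cO(1)$ words suffice?}
\end{center}

\subsection{Our Contributions and Techniques}

We answer both questions negatively. Our first result improves on Theorem~\ref{thm:old}.

\begin{theorem}\label{thm:upper}
For every constant $c$, SSM can be solved with error $n^{-c}$ in $\cO(\log n\log m/\log\log m)$ bits and $\polylog n$ time per character.
\end{theorem}

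Our use of periodicity resembles the way Angrick, Bals, Gawrychowski, Pissis, and Yonemoto~\cite[Section~4]{ABGPY26} carry partial matches across the middle block of a three-block graph. They store the matches as arithmetic progressions (APs). Inside a periodic region all members of an AP behave alike, and at most one alignment can cross the end of the region. (The AP structure itself is classical, and it also underlies Theorem~\ref{thm:old}.) We use this structure in a reduction between streams. If we can detect a prefix of length $q$, then with $\cO(1)$ further words we can replace the pattern by one that is $q$ times shorter. It therefore suffices to match patterns of some length $R$ in $o(\log R)$ words.

We match patterns of length $R=K^K$ in $\cO(K)$ words. To this end, we apply the same reduction $K$ times with $q=K$, but we store each of the $K$ letters of a prefix as a hash of only $\cO(\log n/K)$ bits. Such hashes do collide. However, with high probability only $\cO(K)$ of the stored letters suffer a collision within a window of the text. A single error-correcting sketch, shared by all applications of the reduction, tells us whether a collision affects the current candidate. The main obstacle is that old letters must leave the sketch after we have forgotten them. We overcome it by cancelling each letter against the next one with the same hash.

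Several ingredients have earlier sources. Recoding a string by the gaps between occurrences of a prefix is Durand's derivation by return words~\cite{Dur98}. Reed--Solomon sketches were used for streaming matching in~\cite{CKP19}. Our cancellation is reminiscent of offline memory checking~\cite{BEGKN94} and of Baker's encoding of parameterized strings~\cite{Bak96}.

Our second result shows that the dependence on the number of scales cannot be removed.

\begin{theorem}\label{thm:lower}
Let $\log^2 n\le m\le n/2$ and $\varepsilon\le\min(1/3,\sqrt n/m)$. Every algorithm for SSM on binary strings with error $\varepsilon$ uses $\Omega(\log n\sqrt{\log m})$ bits. This holds even if its random bits are stored for free and it may preprocess the pattern with unlimited resources.
\end{theorem}

The hard input consists of three blocks: the pattern, a string with a border at every scale, and a string that tries to extend one of these borders to an occurrence. After the first block, a small memory knows little about some $\Theta(\sqrt{\log m})$ consecutive scales. After the second block, it must hold a word for each of them. The last step is related to the bound of Jayram and Woodruff for augmented indexing over large domains~\cite{JW13}.

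For $n=m^2$, the two theorems place the space complexity between $\Omega(\log^{3/2}n)$ and $\cO(\log^2n/\log\log n)$ bits. We do not determine its exact order.

\subparagraph{Computational Model.} The upper bound counts all memory, including random seeds and the space used while reading the pattern. The lower bound counts only the bits that are kept after the pattern and between characters of the text. The input does not depend on the algorithm's random choices.

\subparagraph{Paper Organization.} Section~\ref{sec:prelims} collects standard tools. Section~\ref{sec:recap} rederives the space bound of Theorem~\ref{thm:old} in the form that we build on. Sections~\ref{sec:upper} and~\ref{sec:lower} prove Theorems~\ref{thm:upper} and~\ref{thm:lower}, respectively.

\section{Preliminaries}\label{sec:prelims}

Logarithms are binary, and $[k]=\{1,\dots,k\}$. \emph{With high probability} (w.h.p.) means with probability $1-\cO(n^{-c})$, where the constant $c$ can be made as large as we like. Thus we may take union bounds over polynomially many events.

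\subparagraph{Strings.} We write $X(i\dd j]$ for the fragment $X[i+1]\cdots X[j]$. An integer $x\ge1$ is a \emph{period} of $X$ if $X[i]=X[i+x]$ whenever both sides are defined. A \emph{border} of $X$ is a nonempty proper prefix that is also a suffix.

\begin{lemma}[Periodicity lemma~\cite{FW65}]\label{lem:fw}
If $x_1$ and $x_2$ are periods of $X$ and $x_1+x_2\le|X|$, then so is $\gcd(x_1,x_2)$.
\end{lemma}

\subparagraph{Fingerprints and Hashing.} We fix a sufficiently large prime $p=n^{\Theta(1)}$ and regard letters as elements of $\F_p$. For a random $z\in\F_p$, the \emph{fingerprint}~\cite{KR87} of a string $Y$ of length $k$ is $\varphi(Y)=z^k+\sum_jY[j]z^{k-j}$. It can be updated when a letter is appended. Different strings give different polynomials in $z$. Hence $\varphi$ is w.h.p.\ injective on the substrings of any fixed string of length $\cO(n)$.

We also use $k$-wise independent functions whose keys and values have $\cO(\log n)$ bits. Such a function is a truncated random polynomial over a binary field, and it occupies $\cO(k)$ words~\cite{WC81}.

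\subparagraph{Sketches.} Let $V$ be a vector over $\F_p$ indexed by positive integers below $p$. Its \emph{$s$-sketch} consists of the $2s$ sums $\sum_kV[k]k^a$ for $0\le a<2s$. The sketch is linear in $V$. If all indices are shifted by the same amount, the new sketch follows from the old one by the binomial theorem. The next lemma is Reed--Solomon decoding with randomized root finding.

\begin{lemma}[\cite{Mas69,Rab80}]\label{lem:sketch}
If $V$ has at most $s$ nonzero entries, then they can be recovered from its $s$-sketch w.h.p.\ in $(s\log n)^{\cO(1)}$ time and $\cO(s^2)$ words.
\end{lemma}

\subparagraph{Information.} We use the basic properties of mutual information $I$ and divergence $\KL$~\cite{CT06}.

\begin{lemma}\label{lem:kl}
Let $\mu,\nu$ be distributions on a finite set, let $\cE$ be an event, and let $\theta>0$. Then
\[
\KL(\mu\|\nu)\ge\mu(\cE)\log\frac1{\nu(\cE)}-1
\qquad\text{and}\qquad
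\mu\bigl(\{\mu/\nu>2^\theta\}\bigr)\le\frac{\KL(\mu\|\nu)+1}{\theta}.
\]
\end{lemma}
\begin{proof}
For the first inequality, apply data processing to the indicator of $\cE$, whose entropy is at most $1$. The second follows from the first, because $\nu(\{\mu/\nu>2^\theta\})\le2^{-\theta}$.
\end{proof}

\section{Recap: Logarithmically Many Words}\label{sec:recap}

It is convenient to treat the pattern as the beginning of the text. A \emph{prefix matcher} reads a stream $X$ and, at one moment between two letters, receives a \emph{signal}. Its pattern $P$ is the part of $X$ read before the signal. From then on, it must always know whether $P$ is a suffix of the part read so far. To solve SSM, we run a prefix matcher on $PT$ and answer \emph{no} for the first $m-1$ positions of $T$.

\begin{definition}
A \emph{round} for a nonempty pattern $P$ is given by a nonempty prefix $H$ of $P$, called the \emph{head}, and a function that assigns to every string a letter, called its \emph{name}. The \emph{marks} of a string $X$ are the positions $e_0<\dots<e_k$ at which occurrences of $H$ end. Its \emph{gaps} are the fragments $X(e_{j-1}\dd e_j]$, and its \emph{remainder} is $X(e_k\dd|X|]$. The \emph{derived string} $\partial X$ lists the names of the gaps in order.
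\end{definition}

The first mark of $P$ is $|H|$. So $P$ is the concatenation of its head, its gaps, and its remainder.

\begin{lemma}\label{lem:derive}
Suppose that $X$ has a mark and that different gaps of $X$ and $P$ have different names. Then $P$ is a suffix of $X$ if and only if $\partial P$ is a suffix of $\partial X$ and the two remainders are equal.
\end{lemma}
\begin{proof}
Whether a position is a mark depends only on the $|H|$ letters ending there. So if $X$ ends with $P$, the marks of $X$ from position $|X|-|P|+|H|$ onwards are the shifted marks of $P$. Conversely, suppose that $X$ ends with the gaps and the remainder of $P$. They start directly after a mark of $X$, so they are preceded by $H$.
\end{proof}

Algorithm~\ref{alg:level} applies Lemma~\ref{lem:derive} recursively. Each level names its gaps by fingerprints, with its own random $z$. The input of a level is independent of this $z$, so w.h.p.\ no fingerprints collide. A level is allocated when its first letter arrives. If it receives the signal before any letter, its pattern is empty; it then always answers \emph{yes} and has no successor.

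\begin{algorithm}[ht]
\textbf{Input:} Stream $X$ with a signal, and a rule for choosing the head $H$
\begin{enumerate}
\item Detect the marks of $X$.\label{step:marks}
\item From the first mark on, maintain the fingerprint of the remainder. At every later mark, send the fingerprint of the completed gap to the next level.
\item On the signal, store the fingerprint of the remainder and forward the signal.
\item Answer \emph{yes} if and only if the next level currently answers \emph{yes} and the remainder has the stored fingerprint.
\end{enumerate}
\caption{One level of a prefix matcher.}\label{alg:level}
\end{algorithm}

Apart from Step~\ref{step:marks}, a level takes $\cO(1)$ words. In a \emph{run round}, the head is the shortest prefix of $P$ that contains two different letters, or $P$ itself if there is no such prefix. This head has the form $\mathtt a^r\mathtt b$ or $\mathtt a^r$. It can be learned online, and its marks can be detected with a counter. So a run round takes $\cO(1)$ words in total.

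\begin{corollary}\label{cor:simple}
There is a prefix matcher that uses $\cO(\log|P|)$ words for $|P|\ge2$ and is correct w.h.p.
\end{corollary}
\begin{proof}
Use run rounds on all levels. If $H=P$, then $\partial P$ is empty. Otherwise $H=\mathtt a^r\mathtt b$ has no border, so its occurrences are disjoint and $|\partial P|\le|P|/2$.
\end{proof}

\section{Skipping Scales Yields Sublogarithmically Many Words}\label{sec:upper}

A run round may spend a word and only halve the pattern. In this section we make each word shorten the pattern by a factor of $(\log m)^{\Omega(1)}$.

\subsection{How Periodicity Lets Us Skip Scales}

In a \emph{$q$-round}, the head is $P[1\dd\min(q,|P|)]$. A long head alone guarantees no progress, since its marks may be dense. But dense marks form an AP, and all its gaps are equal.

\begin{lemma}\label{lem:ap}
If two consecutive gaps have total length at most $|H|$, then they are equal.
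\end{lemma}
\begin{proof}
Let the three marks be $e$, $e+x_1$, and $e+x_1+x_2$. Both $x_1$ and $x_2$ are periods of $H$, so $x=\gcd(x_1,x_2)$ is one too, by Lemma~\ref{lem:fw}. The first two occurrences overlap in $|H|-x_1\ge x$ letters, and the last two in $|H|-x_2\ge x$ letters. Hence the union of the three occurrences has period $x$. It follows that $e+x$ and $e+x_1+x$ are marks, so $x_1=x_2=x$. Both gaps equal the suffix of $H$ of length $x$.
\end{proof}

An AP of marks thus becomes a run of one letter in the derived string. A subsequent run round places a mark only where such a run ends.

\begin{lemma}\label{lem:shrink}
For any choice of names, a $q$-round followed by a run round turns $P$ into a string of length at most $|P|/q$. (We stop early if the pattern becomes empty.)
\end{lemma}
\begin{proof}
Suppose that the result is nonempty. Then the first head has length $q$, and the second has the form $\mathtt a^r\mathtt b$. The occurrences of the second head are disjoint, so every gap of the second round ends with $\mathtt{ab}$. These letters name two different consecutive gaps of the first round. By Lemma~\ref{lem:ap}, they cover more than $q$ letters of $P$. Distinct gaps of the second round cover disjoint parts of $P$.
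\end{proof}

Our task is now to detect a long head cheaply. The next two subsections prove the following.

\begin{lemma}\label{lem:short}
Let $K\ge3$ be an integer with $K^3\le\log n$, and let $R=K^K$. In one pass over a string $U$ of length $R$, using $\cO(K^2)$ words, we can compute a summary of $\cO(K)$ words with the following property. For every fixed string $W$ of length at most $2R$, we can w.h.p.\ report the occurrences of $U$ in $W$ as they end, in one pass over $W$. This pass keeps $\cO(K)$ words between characters and uses $\cO(K^2)$ words of temporary space. Both passes take $\polylog n$ time per character.
\end{lemma}

\subsection{How to Summarize a Short Pattern}

Let $c$ be a large integer constant, and set
\[
\rho=n^{1/K},\qquad \kappa=\lceil5\log\rho\rceil,\qquad t=cK.
\]
Since $K\log K\le K^2\le(\log n)/K$, we have $R\le\rho$. A \emph{hash} is a $\kappa$-bit value. Note that $K$ hashes, or $K$ integers from $[0,2R]$, fit into $\cO(1)$ words. Note also that $\rho^{-t}=n^{-c}$.

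We draw one fingerprint function $\varphi$ and condition on its being injective on the substrings of $U$ and $W$. The \emph{value} of a fragment is its fingerprint.

\subparagraph{Levels.} Let $U_0=U$ and $U_{i+1}=\partial U_i$, using a $K$-round for even $i$ and a run round for odd $i$. Here we name a gap by the concatenation of its letters. Every letter of $U_i$ is therefore a nonempty fragment of $U$, which we call a \emph{phrase}. Two phrases are the same letter if they have the same value. The \emph{position} of a phrase, or of a mark at that phrase, is the position in $U$ of its last character.

Let $h$ be the least index for which $U_h$ is empty. Lemma~\ref{lem:shrink} leaves at most one letter after $2K$ rounds, so $h\le2K+1$. Let $H_i$ be the head of level $i$, and let $\ell_i$ be the total number of characters in $H_0,\dots,H_{i-1}$. The phrases of $U_i$ tile a fragment of $U$ that starts at position $\ell_i+1$, and those of $H_i$ tile $U(\ell_i\dd\ell_{i+1}]$. Level $h-1$ has a single mark, at position $\ell_h$. We write $\tau=U(\ell_h\dd R]$.

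\subparagraph{Labels.} A \emph{label} is a pair $(i,x)$, where $i$ is even and $x$ is the value of a phrase of $H_i$. There are at most $K(K+1)\le R$ labels. The strings $U$ and $W$ together have at most $3R^2$ nonempty fragments. Hence
\begin{equation}\label{eq:pairs}
\text{there are at most $\rho^4$ pairs of a label and a fragment of $U$ or $W$.}
\end{equation}

We cannot afford to keep the labels, so we hash them with a $2t$-wise independent function $f$. A phrase of level $i$ with value $y$ \emph{carries} the label $(i,x)$ if $f(i,y)=f(i,x)$. This carrier is \emph{genuine} if $y=x$. We call $f$ \emph{clean} if all carriers in all the strings $U_i$ are genuine. For clean $f$, different labels of one level have different hashes, so no phrase can carry two labels.

For a label $\lambda=(i,x)$, let $o_\lambda$ be the position of the last phrase of $U_i$ with value $x$. Define a vector $E$ by $E[i,o_\lambda]=x$ for all labels $\lambda=(i,x)$, with zeros elsewhere. In sketches, we represent the pair $(i,j)$ by the index $jh+i$.

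The \emph{summary} consists of:
\begin{enumerate}
\item $\varphi$, a clean $f$, and an independently drawn $2t$-wise independent hash function $g$;
\item the heads of the odd levels, and the sequence of hashes of the head of each even level;
\item the numbers $\ell_i$ and $o_\lambda$, the value $\varphi(\tau)$, and the $5t$-sketch of $E$.
\end{enumerate}

\begin{lemma}\label{lem:summary}
The summary occupies $\cO(K)$ words. It can be computed w.h.p.\ in one pass over $U$ with $\cO(K^2)$ words.
\end{lemma}
\begin{proof}
The summary contains $\cO(K^2)$ hashes and positions, which fit into $\cO(K)$ words. Everything else takes $\cO(h+t)$ words.

While reading $U$, each even level stores the values of its head and of its last $K$ phrases. Each level also maintains the value of the fragment read since its last mark. This yields all phrases and marks exactly, and with them the numbers $\ell_i$ and $o_\lambda$ and the nonzero entries of $E$. At the end, $\varphi(\tau)$ is the value maintained by level $h-1$, or by level $h-2$ if $H_{h-1}$ was completed only by the end of $U$.

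By~\eqref{eq:pairs}, a random $f$ fails to be clean with probability at most $\rho^42^{-\kappa}\le1/\rho$. We draw $t$ independent candidates, which takes $\cO(K^2)$ words. W.h.p.\ one of them is clean. We find it by comparing every arriving phrase of an even level, under every candidate, with the head phrases stored so far on that level.
\end{proof}

\subsection{How to Match with Unreliable Hashes}

We parse $W$ in the same way as $U$, except that the even levels see only hashes. Let $W_0=W$. On an odd level, the marks of $W_i$ are the ends of the occurrences of $H_i$. On an even level, they are the ends of the sequences of $|H_i|$ consecutive phrases whose hashes agree with those of $H_i$. The phrases of $W_{i+1}$ are the fragments of $W$ between consecutive marks of $W_i$. Positions now refer to $W$.

To compute this parse online, each level keeps either a counter or its last $K$ hashes. It also keeps the value of the fragment read since its last mark. This takes $\cO(1)$ words per level. We thus learn the full value of every phrase at the moment it ends, although we cannot keep it.

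Consider the carriers of one label in $W_i$, from left to right. A carrier is a \emph{switch} if the next carrier has a different value. Algorithm~\ref{alg:carrier} enters every carrier into a vector $D$ and later tries to cancel it with its successor. We store $D$ only through its $5t$-sketch.

Cancellation fails exactly at the switches. A single collision may cause many switches, since the text can alternate between the two colliding values. We therefore compare successive carriers with a fresh hash, called a \emph{tag}. Once a tag exposes a switch, the label becomes \emph{watched}, and we spend a full word on it.

\begin{algorithm}[ht]
\textbf{Input:} A new carrier of the label $\lambda$ on level $i$, with value $y'$ and position $j'$\\
\textbf{Initially:} $D=0$, all $s_i=0$, and no label is watched
\begin{enumerate}
\item If $\lambda$ has an earlier carrier, let $j=j_\lambda$ and do one of the following.
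\begin{enumerate}[label=(\alph*)]
\item If $\lambda$ is not watched, subtract $y'$ from $D[i,j]$. If moreover $g(i,j,y')$ differs from the tag of $\lambda$, declare $\lambda$ watched.
\item If $\lambda$ was already watched, let $y$ be its stored value and subtract $y$ from $D[i,j]$. If moreover $y\ne y'$, set $s_i\coloneqq\max(s_i,j)$.
\end{enumerate}
\item Add $y'$ to $D[i,j']$. Set $j_\lambda\coloneqq j'$, and set the tag of $\lambda$ to $g(i,j',y')$.
\item If $\lambda$ is watched, store $y'$ as its value.
\end{enumerate}
\caption{Processing a carrier.}\label{alg:carrier}
\end{algorithm}

Suppose that we have processed $W[1\dd e]$ on all levels, where $e\ge R$. Let $\Delta=e-R$, and define $F[i,j]=D[i,j]-E[i,j-\Delta]$. We report an occurrence ending at $e$ if the following three tests succeed.
\begin{enumerate}[label=(T\arabic*)]
\item Level $h-1$ has a mark, and the fragment after its last mark has value $\varphi(\tau)$.\label{t1}
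\item Every label $\lambda$ has a carrier, and $j_\lambda=\Delta+o_\lambda$.\label{t2}
\item For every even $i$, we have $s_i\le\Delta+\ell_i$ and $F[i,j]=0$ for all $j>\Delta+\ell_i$.\label{t3}
\end{enumerate}

\begin{lemma}\label{lem:test}
The three tests succeed if and only if $U$ is a suffix of $W[1\dd e]$.
\end{lemma}
\begin{proof}
We first show that, given~\ref{t2}, test~\ref{t3} is equivalent to the following statement:
\begin{equation}\label{eq:genuine}
\text{on every even level $i$, all carriers at positions greater than $\Delta+\ell_i$ are genuine.}
\end{equation}
Fix a label $\lambda=(i,x)$. Its last carrier is at position $\Delta+o_\lambda>\Delta+\ell_i$. So its carriers beyond $\Delta+\ell_i$ are all genuine if and only if the last one is genuine and none of them is a switch. If the last carrier has value $y$, its entry in $F$ is $y-x$. Now take an earlier carrier with value $y$, whose successor has value $y'$. In case~(a) of Algorithm~\ref{alg:carrier}, its entry in $F$ is $y-y'$. In case~(b), its entry is $0$, and its position entered the maximum $s_i$ exactly if $y\ne y'$. All entries of $F$ that belong to no carrier are zero. This proves the equivalence.

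Suppose that $U$ ends at $e$. We claim that the phrases of $W_i$ at positions greater than $\Delta+\ell_i$ are exactly those of $U_i$, shifted by $\Delta$. This is clear for $i=0$. Assume it for $i$. The marks of $W_i$ at positions at least $\Delta+\ell_{i+1}$ depend only on this copy of $U_i$. They are the shifted marks of $U_i$: for odd $i$ by definition, and for even $i$ because $f$ is clean. This gives the claim for $i+1$, and for $i=h-1$ it gives~\ref{t1}. Since $f$ is clean, the claim also implies~\ref{t2} and~\eqref{eq:genuine}.

Conversely, suppose that the tests succeed. By~\ref{t1}, level $h-1$ has a mark at $\Delta+\ell_h$, followed by $\tau$. We proceed by downward induction. Assume that level $i$ has a mark at $\Delta+\ell_{i+1}$, and consider the $|H_i|$ phrases of $W_i$ that produced it.

If $i$ is odd, they equal $H_i$. If $i$ is even, they carry the labels of $H_i$, and we inspect them from right to left. When all phrases to the right of the current one are genuine, its position is that of its counterpart in $H_i$, shifted by $\Delta$. This position exceeds $\Delta+\ell_i$, so the current phrase is genuine by~\eqref{eq:genuine}.

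In both cases $W(\Delta+\ell_i\dd\Delta+\ell_{i+1}]=U(\ell_i\dd\ell_{i+1}]$. If $i>0$, the first of these phrases starts directly after a mark of level $i-1$, which is therefore at $\Delta+\ell_i$. This completes the induction and shows that $W(\Delta\dd e]=U$.
\end{proof}

It remains to show that few labels are watched and that the sketch determines $F$.

\begin{lemma}\label{lem:sparse}
W.h.p., fewer than $2t$ labels are ever watched, and $F$ has fewer than $5t$ nonzero entries whenever~\ref{t2} holds.
\end{lemma}
\begin{proof}
Call a label $(i,x)$ \emph{confused} if $f(i,x)=f(i,y)$ for the value $y\ne x$ of some fragment of $U$ or $W$. We then call $(i,y)$ a witness. Neither the set of labels nor the set of fragment values depends on $f$.

Fix one of the $t$ candidates for $f$, and suppose that it confuses at least $2t$ labels. We repeatedly pick a confused label that has not yet been picked as a label or as a witness, together with a witness for it. Each pick uses at most two keys, so we can make $t$ picks. In a fixed sequence of this kind, every equality involves a key that occurs in no earlier equality. By $2t$-wise independence, all $t$ equalities hold with probability $2^{-\kappa t}\le\rho^{-5t}$. By~\eqref{eq:pairs}, there are at most $\rho^{4t}$ sequences. So, except with probability $t\rho^{-t}$, every candidate confuses fewer than $2t$ labels.

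Next, call a switch on level $i$ at position $j$ \emph{missed} if $g(i,j,y)=g(i,j,y')$, where $y$ is its value and $y'$ is that of its successor. The set of switches and their values do not depend on $g$. There are at most $2Rh\le\rho^4$ switches, and their pairs $(i,j)$ are distinct. So the probability that at least $t$ switches are missed is at most $\rho^{4t}2^{-\kappa t}\le\rho^{-t}$.

Assume that neither bad event occurs. A watched label has had a switch, and a label with a switch is confused. This proves the first assertion. Given~\ref{t2}, a nonzero entry of $F$ belongs to a last carrier that is not genuine, to a switch that made its label watched, or to a missed switch. There are fewer than $2t$, $2t$, and $t$ of these, respectively.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:short}]
We compute the summary by Lemma~\ref{lem:summary}. While reading $W$, we keep $\cO(1)$ words per level, a position and a tag per label, the values of the watched labels, and the sketch of $D$. We abort if $2t$ labels become watched. The total is $\cO(K)$ words.

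Tests~\ref{t1} and~\ref{t2} read stored data. If they succeed, we shift the sketch of $E$ by $\Delta h$ and subtract it from the sketch of $D$. By Lemmas~\ref{lem:sparse} and~\ref{lem:sketch}, we recover $F$ w.h.p.\ in $\cO(K^2)$ words of temporary space. We can then evaluate~\ref{t3}. The answer is correct by Lemma~\ref{lem:test}. Each character creates at most one phrase per level, so both passes take $\polylog n$ time per character.
\end{proof}

\subsection{Putting Everything Together}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $K=\lfloor(\log m)^{1/3}\rfloor$ and $R=K^K$. If $K<3$, then $m$ is bounded and Corollary~\ref{cor:simple} suffices. Otherwise, we run Algorithm~\ref{alg:level} on $PT$, alternating between $R$-rounds and run rounds. By Lemma~\ref{lem:shrink}, there are $\cO(1+\log m/\log R)$ levels.

Consider the level of an $R$-round, with stream $X$ and head $H$. It detects its marks as follows.
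\begin{enumerate}
\item It starts the prefix matcher of Corollary~\ref{cor:simple} for $H$, which takes $\cO(\log R)=\cO(K^2)$ words. In parallel, it builds the summary of Lemma~\ref{lem:short}.
\item If the signal arrives before $R$ letters do, it keeps this prefix matcher forever. Its derived pattern is then empty, so this happens only on the last level with a nonempty pattern.
\item Otherwise, it discards the prefix matcher after $2R$ letters. For every $a\ge1$, it applies Lemma~\ref{lem:short} to $W=X(aR\dd(a+2)R]$, truncated at the end of the stream, to find the marks in the second half of this window. At most two windows are open at a time.
\end{enumerate}

Apart from the exception in Step~(2), such a level needs $\cO(K^2)$ words while it is \emph{young}, that is, while it has received between $1$ and $2R$ letters. Afterwards it needs $\cO(K)$ words.

Take the lowest young level. It has sent at most $R$ letters, so the following run round has sent fewer than $R$. The next $R$-round has thus not allocated a successor. Hence at most two levels are young at any time. All levels share the temporary space. The total number of words is
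\[
\cO\Bigl(K\Bigl(1+\frac{\log m}{K\log K}\Bigr)+K^2\Bigr)=\cO\Bigl(\frac{\log m}{\log\log m}\Bigr).
\]

All levels, and the mark detectors inside them, use independent random choices. So the input of each component is independent of its own choices, and a union bound over levels and windows bounds the error. Each input character causes at most one letter per level, which gives the time bound.
\end{proof}

\subparagraph{Why not a larger $K$?} Each level in the proof of Lemma~\ref{lem:short} keeps a full fingerprint of its current fragment, and the $K$ hashes of a head must fit into comparable space. This method therefore cannot shorten the pattern by more than a polylogarithmic factor per word.

\section{Lower Bound}\label{sec:lower}

We first analyze a game with one player for each of the three blocks of the input. We then embed the game in SSM.

\subsection{A Game with Three Blocks}

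Let $u$ and $w$ be positive integers, and let $h=w^2$. Let $X=(X_1,\dots,X_h)$ consist of independent uniform $u$-bit strings. We write $X_{\le j}$ and $X_{(j,b]}$ for its subsequences. A \emph{trial} has a \emph{type} $(i,j)$, where $i\in[h]$ and $j\in\{i-1,i\}$. It produces a sequence $Y$ of $w\lceil i/w\rceil$ strings with $Y_{\le j}=X_{\le j}$. The other entries of $Y$ are fresh uniform $u$-bit strings.

An \emph{$S$-bit protocol} consists of:
\begin{enumerate}
\item a random variable $A\in\{0,1\}^S\cup\{\bot\}$, which may depend on $X$ but not on the fresh entries;
\item a function $B=B(A,Y)\in\{0,1\}^S$;
\item a function $C(B,X,i)\in\{0,1\}$.
\end{enumerate}
The protocol \emph{errs} if $A\ne\bot$ and $C$ differs from the indicator of $Y_{\le i}=X_{\le i}$.

\begin{lemma}\label{lem:game}
Suppose that an $S$-bit protocol has $\Pr[A=\bot]\le1/3$ and errs with probability at most $2^{-u}$ on a trial of each type. Then $S+1\ge w(u/32-1)$.
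\end{lemma}

The idea is to find $w$ consecutive entries of $X$ about which $A$ says little. There we can draw $Y$ so that it looks correct in view of $A$, and the error grows only moderately. The second player then cannot tell where $Y$ starts to be wrong, and must describe all $w$ entries.

\begin{proof}
Assume that $S+1<w(u/32-1)$; in particular, $u>32$. The entropy of $A$ is at most $S+1$. By the chain rule, there are consecutive multiples $a$ and $b=a+w$ of $w$ in $[0,h]$ such that
\begin{equation}\label{eq:window}
I(A;X_{(a,b]}\mid X_{\le a})<u/32-1.
\end{equation}

For $j\in[a,b]$, we define two distributions $\nu_j$ and $\mu_j$ of $(X,A,Y)$, where $Y$ has $b$ entries. In both, $(X,A)$ has its given distribution and $Y_{\le j}=X_{\le j}$. Under $\nu_j$, the entries $Y_{(j,b]}$ are fresh and uniform, as in a trial. Under $\mu_j$, they are a fresh sample from the conditional distribution of $X_{(j,b]}$ given $(A,X_{\le j})$. Under every $\mu_j$, the pair $(A,Y)$ is distributed as $(A,X_{\le b})$. We call this the \emph{common distribution}.

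On the support of $\nu_j$, the ratio $\mu_j/\nu_j$ is a function $r_j(A,Y)$. Moreover,
\[
\KL(\mu_j\|\nu_j)=I(A;X_{(j,b]}\mid X_{\le j})<u/32-1,
\]
by~\eqref{eq:window} and the chain rule. Let $G_j$ be the indicator of $r_j(A,Y)\le2^{u/2}$. Lemma~\ref{lem:kl} gives $\Pr[G_j=0]\le1/16$ under the common distribution. Set $B^+=(B,G_a,\dots,G_{b-1})$. This is a function of $(A,Y)$ with $S+w$ bits.

Fix $i\in(a,b]$. Let $\cE$ be the event that $A\ne\bot$, $G_{i-1}=1$, and $C(B,X,i)=1$. It is determined by $(X,A,B^+)$. Under $\nu_{i-1}$, it implies that the protocol errs or that the fresh entry $Y_i$ equals $X_i$. Since it also implies $G_{i-1}=1$,
\[
\mu_{i-1}(\cE)\le2^{u/2}\,\nu_{i-1}(\cE)\le2^{1-u/2}.
\]
Under $\mu_i$, we have $Y_{\le i}=X_{\le i}$. So $\cE$ fails only if $A=\bot$, or $G_{i-1}=0$, or $G_i=0$, or the protocol errs while $G_i=1$. Thus
\[
\mu_i(\cE)\ge1-\frac13-\frac2{16}-2^{u/2}\cdot2^{-u}\ge\frac12.
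\]
By Lemma~\ref{lem:kl}, the divergence of the distribution of $(X,A,B^+)$ under $\mu_i$ from that under $\mu_{i-1}$ is at least $u/4-3/2$.

We now evaluate this divergence. The pair $(X,A)$ has the same distribution on both sides. Given $(X,A)$, the distribution of $B^+$ under $\mu_j$ is its common distribution conditioned on $A$ and on $Y_{\le j}=X_{\le j}$. Also, $(A,X_{\le i})$ is distributed as $(A,Y_{\le i})$. The divergence therefore equals $I(B^+;Y_i\mid A,Y_{\le i-1})$, computed in the common distribution. Summing over $i$ gives
\[
S+w\ge I(B^+;Y_{(a,b]}\mid A,Y_{\le a})=\sum_{i=a+1}^bI(B^+;Y_i\mid A,Y_{\le i-1})\ge w\Bigl(\frac u4-\frac32\Bigr).
\]
So $S\ge w(u/4-5/2)$. As $u>32$, this contradicts our assumption.
\end{proof}

\subsection{A Border at Every Scale}

For a sequence $Y$ of $u$-bit strings, we use the Zimin words~\cite{Zim84}: $Z_0(Y)$ is empty, and
\[
Z_i(Y)=Z_{i-1}(Y)\cdot Y_i\cdot Z_{i-1}(Y).
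\]
The string $Z_i(Y)$ has length $(2^i-1)u$ and determines $Y_{\le i}$. It is both a prefix and a suffix of $Z_b(Y)$ for every $b\ge i$.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We may assume that $n$ is large. Set $u=\lfloor\frac13\log n\rfloor$, $w=\lfloor\sqrt{(\log m)/2}\rfloor$, and $h=w^2$. Then $2^h\le\sqrt m$ and $u\le\sqrt m$, so $|Z_h(X)|\le m$. Let the pattern $P$ be $Z_h(X)$, padded at the end with zeros to length $m$.

Consider a trial of type $(i,j)$ that produces a sequence $Y$ with $b$ entries. We encode it as the string
\[
Z_b(Y)\cdot P\bigl((2^i-1)u\dd m\bigr].
\]
The last $m$ characters of this string are $P$ with its prefix $Z_i(X)$ replaced by $Z_i(Y)$. So an occurrence of $P$ ends at its last character if and only if $Y_{\le i}=X_{\le i}$. We call the algorithm's answer at this character the \emph{verdict} of the trial.

The text consists of $r=\lfloor n/(2m)\rfloor\ge n/(4m)$ encoded trials. Their types are uniform among the $2h$ possibilities, and their types and fresh entries are independent. We pad each trial at the end with zeros to length $2m$, and the whole text to length $n$.

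Take an algorithm with $S$ bits of memory and error $\varepsilon$. Fix its random bits so that, on this input distribution, some verdict is wrong with probability at most $\varepsilon$. For some $k\in[r]$, the probability that the first wrong verdict is that of trial $k$ is at most $\varepsilon/r$.

We turn trial $k$ into a protocol. Let $A=\bot$ if an earlier verdict is wrong, and otherwise let $A$ be the memory just before trial $k$. Let $B(A,Y)$ be the memory after reading $Z_b(Y)$ from state $A$, with an arbitrary value for $A=\bot$. Let $C(B,X,i)$ be the verdict obtained by continuing from state $B$.

We have $\Pr[A=\bot]\le\varepsilon\le1/3$. The type of trial $k$ is independent of $(X,A)$. So, on each type, the protocol errs with probability at most
\[
\frac{2h\varepsilon}{r}\le\frac{8h\varepsilon m}{n}\le\frac{8h}{\sqrt n}\le n^{-1/3}\le2^{-u}.
\]
Lemma~\ref{lem:game} now gives $S+1\ge w(u/32-1)=\Omega(\log n\sqrt{\log m})$.
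\end{proof}

Theorems~\ref{thm:upper} and~\ref{thm:lower} exclude both ends of the previously known range and leave the following question.

\begin{openquestion}
For $n$ polynomial in $m$, can SSM be solved with error $1/n$ in $\cO(\log^{1-\delta}m)$ words for some constant $\delta>0$?
\end{openquestion}

\end{document}
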